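\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Law}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
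\DeclareMathOperator{\avg}{avg}

\begin{document}
\title[The limit profile of Kac's walk on rotation matrices]{Kac's walk on rotation matrices mixes in $n^2/2-n/4$ steps, with a Gaussian profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kac's walk on $\SO(n)$ multiplies by random rotations in coordinate planes. Its total-variation mixing time was recently shown to be of order $n^2$, leaving open the constant and the existence of cutoff.

We determine the whole transition to equilibrium. After $n^2/2-n/4+s\sqrt n/2$ steps, the distance to Haar measure converges to the Gaussian tail $\Phi(-s)$. The only obstruction to mixing is a count of parameters, corrected for the steps that repeat an earlier rotation.

The proof has two parts. The Malliavin covariance matrix has a polynomially bounded inverse once the number of non-repeating steps exceeds $\dim\SO(n)$ by $n^{o(1)}$. An entropy inequality shows that, at any fixed polynomially small resolution, the walk is already uniform well before that time.
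\end{abstract}
\maketitle

\section{Introduction}

Kac's walk began as a model of collisions in a gas \cite{Kac}, and Hastings proposed its matrix version as a way to sample random rotations \cite{Hastings}. It has become a standard example of a high-dimensional Markov chain whose steps are singular with respect to its stationary measure.

Let $N=\binom n2=\dim\SO(n)$. A \emph{plane} is a pair $e=\{i,j\}$ of coordinates, and $R(e,\theta)$ is the rotation by $\theta$ in that plane. The walk is
\[
X_0=\mathrm{Id},\qquad X_t=R(e_t,\theta_t)X_{t-1},
\]
where the planes $e_t$ and the angles $\theta_t\in[0,2\pi)$ are independent and uniform. Let $\mu$ be Haar measure, and set
\[
d_n(t)=\|\Law(X_t)-\mu\|_{\TV},\qquad \tau_{\rm mix}(\eps)=\min\{t:d_n(t)\le\eps\}.
\]
By invariance, every starting point gives the same distance.

Counting dimensions gives $\tau_{\rm mix}\ge N$. Pillai and Smith proved that $\tau_{\rm mix}=O(n^2\log n)$ and conjectured that this order is sharp \cite{PS26}. Jiang then removed the logarithm, proving $\tau_{\rm mix}(\eps)\le26600N$ for large $n$, and left the question of cutoff open \cite{Jiang26}. We find the cutoff time to second order, the window, and the limit profile. Write $\Phi$ for the standard normal distribution function.

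\begin{theorem}\label{thm:main}
For every $s\in\R$,
\[
\lim_{n\to\infty}d_n\Bigl(\Bigl\lfloor N+\frac n4+\frac{s\sqrt n}2\Bigr\rfloor\Bigr)=\Phi(-s).
\]
In particular, for every $\eps\in(0,1)$,
\[
\tau_{\rm mix}(\eps)=\frac{n^2}2-\frac n4-\frac{\Phi^{-1}(\eps)}2\sqrt n+o(\sqrt n).
\]
\end{theorem}

\subsection{Our contribution and its connection to parameter counting}

Say that step $t$ is \emph{repeating} if some earlier plane intersects $e_t$ and the latest such plane equals $e_t$. A repeating rotation commutes with all rotations in between, so it merges with the earlier one and adds no parameter. Let $\ell_t$ be the number of non-repeating steps up to time $t$. On the event $\ell_t<N$, the matrix $X_t$ lies in a fixed Haar-null set. About $n/4$ of the first $N$ steps are repeating, with standard deviation about $\sqrt n/2$. This gives the lower bound in Theorem~\ref{thm:main}.

The content of the theorem is that nothing else delays mixing. Together with Lemma~\ref{lem:clt} and monotonicity in $t$, it says that
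\[
\sup_{t\ge0}\bigl|d_n(t)-\Prob(\ell_t<N)\bigr|\longrightarrow0.
\]
The window $\sqrt n$ is much shorter than the relaxation time, which is asymptotic to $2n$. Most coordinates are not even touched during the transition. One therefore cannot first wait for a density to form and then let the spectral gap flatten it. We argue in the opposite order: the walk equidistributes while it is still singular, and is mixed as soon as it becomes smooth.

\subsection{Related Work}

Diaconis and Saloff-Coste gave the first quantitative bounds for this walk \cite{DSC}, and its spectral gap was computed in \cite{CCL,Maslen}. Oliveira proved Wasserstein mixing in $O(n^2\log n)$ steps \cite{Oliveira}. In total variation, the polynomial bounds of \cite{Jiang17,PS18} were followed by \cite{PS26} and \cite{Jiang26}. The order $n^2$ was also announced in the preprint \cite{Liu}, since withdrawn. Cutoff is known for the conjugation-invariant walk with uniformly random planes \cite{HJ}, and for Kac's walk on the sphere started from a coordinate vector \cite{JM}. Of these results, our proof uses only the spectral gap.

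Several ideas are borrowed. The covariance matrix $M_t$ and its martingale structure come from \cite{PS26}. Short runs of the walk are treated as Haar rotations for low-degree tests in \cite{PSV,Jiang26}. Regularized inverses of $M_t$, partial traces, and a cutoff integration by parts in the angles appear in \cite{Jiang26}, and the last also appears in \cite{Liu}. Lemma~\ref{lem:flat} adapts to $\SO(n)$ the recursive method of \cite{RT,BLNV}. The monotonicity of entropy increments goes back to \cite{KV}, and the passage from entropy to mixing through the spectral gap is as in \cite{Salez}. The main new ingredients are the nearly exact rank estimate of Sections~\ref{sec:local} and~\ref{sec:cov} and the entropy inequality of Section~\ref{sec:entropy}.

\section{Notation and Geometry of $\SO(n)$}

\subsection{Basic Notation}

Constants $c,C>0$ are absolute unless they carry a subscript, and may change from line to line. We take $n$ large in terms of all fixed parameters. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. The norm $\|\cdot\|$ of a matrix is its operator norm, and $\avg_e$ is the average over the $N$ planes. The first $t$ updates generate the $\sigma$-algebra $\F_t$. We ignore the rounding of times where it plays no role, and put
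\[
b=\lceil n\log^2n\rceil .
\]

Let $K_e$ average a function over the \emph{circles} $\theta\mapsto R(e,\theta)x$. The transition operator $K=\avg_eK_e$ is positive semidefinite on $L^2(\mu)$. By \cite{CCL,Maslen}, its spectral gap is
\begin{equation}\label{eq:gap}
\frac{n+2}{2n(n-1)}\ge\frac1{2n}.
\end{equation}

\subsection{Geometry}

Give $\so(n)$ the inner product $\ip uv=\frac12\Tr(u^\top v)$. It has an orthonormal basis $(a_e)$ with $R(e,\theta)=\exp(\theta a_e)$, and
\[
|[u,v]|\le C|u||v|,\qquad \sum_e|[u,a_e]|^2=2(n-2)|u|^2 .
\]
The resulting bi-invariant metric has Ricci curvature $(n-2)/2$. Hence $\mu$ satisfies a Poincar\'e inequality with constant $C/n$.

Write $u\otimes u$ for the operator $\ip u\cdot u$ on $\so(n)$. The \emph{partial trace} $\T$ is the linear map from symmetric operators on $\so(n)$ to $n\times n$ matrices determined by $\T(u\otimes u)=u^\top u$. It satisfies
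\[
0\preceq\T(u\otimes u)\preceq|u|^2I,\qquad \T(I)=(n-1)I .
\]

For a smooth function $f$, define
\[
L_uf(x)=\tfrac d{ds}f(e^{su}x)\big|_{s=0},\qquad \ip{\nabla f(x)}u=\tfrac d{ds}f(xe^{su})\big|_{s=0}.
\]
Put $L_e=L_{a_e}$. The Laplacian $\Delta=\sum_eL_e^2$ generates the heat semigroup $H_\tau=e^{\tau\Delta}$, which commutes with all translations. If $Y$ has a smooth positive density $p$, $U$ is independent of $Y$, and $q$ is the density of $UY$, then
\begin{equation}\label{eq:score}
\nabla\log q(UY)=\E[\nabla\log p(Y)\mid UY].
\end{equation}

Finally, define
\[
v_t=\Ad(X_{t-1}^{-1})a_{e_t},\qquad J_t=[v_1\ \cdots\ v_t],\qquad M_t=J_tJ_t^\top .
\]
Since $\partial_{\theta_s}X_t=X_tv_s$, the matrix $J_t$ is the Jacobian of the endpoint and $M_t$ is its Malliavin covariance. As in \cite{PS26},
\begin{equation}\label{eq:iso}
\E[v_t\otimes v_t\mid\F_{t-1}]=I/N .
\end{equation}
The inner products $\alpha_{st}=\ip{v_s}{v_t}$, $s<t$, depend only on the updates $s,\dots,t$. Reversing the order of the updates and negating the angles preserves their law and these inner products, so \eqref{eq:iso} may also be used backwards in time. A repeating step duplicates a column of $J_t$, so $\rank M_t\le\ell_t$.

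\section{Proof sketch}

The upper bound rests on two propositions.

\begin{proposition}[Non-degeneracy]\label{prop:cov}
There is an absolute constant $C_0$ such that, for every fixed $\eps>0$, with probability $1-o(1)$,
\[
M_t\succeq n^{-C_0}I\quad\text{for all $t$ with }\ell_t\ge N+n^\eps .
\]
\end{proposition}

\begin{proposition}[Mixing at polynomial scales]\label{prop:coarse}
For every $B\ge1$ there is $\eps>0$ such that, uniformly in $t\ge(1-\eps)N$,
\[
\|H_{n^{-B}}\Law(X_t)-\mu\|_{\TV}=o(1).
\]
\end{proposition}

On the event $M_t\succeq n^{-C_0}I$, integration by parts shows that a polynomially small amount of heat flow barely changes the law of $X_t$. Proposition~\ref{prop:coarse} says that the same heat flow makes the law uniform. Section~\ref{sec:main} combines these facts.

For Proposition~\ref{prop:cov}, we build a well-conditioned family from the columns of $J_t$ while wasting only $n^\eps$ of the non-repeating ones. Columns far apart in time are in generic position (Section~\ref{sec:frames}). Among nearby columns there are many strongly correlated pairs, far too many to discard. These pairs are almost always isolated, and one Gram--Schmidt step repairs each of them (Section~\ref{sec:local}). Section~\ref{sec:cov} then adds the columns block by block, and the last few one at a time.

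For Proposition~\ref{prop:coarse}, let $p$ be the density of the walk after a short heat flow. If $\nabla\log p$ is large, the last $b$ steps force $\log p$ to have nearly constant negative second derivative along most circles. A periodic density can do this only by being polynomially small on much of the circle. The next step then lowers the relative entropy by order $\log n$ (Section~\ref{sec:entropy}). On the other hand, refining the resolution by a constant factor at time $t$ costs only about $N-t$ units of entropy. The spare factor $\log n$ lets us reach every polynomial resolution (Section~\ref{sec:scales}).

\section{The random-matrix input}\label{sec:frames}

In this section $U$ is Haar distributed, or has the law of $X_t$ for some $t\ge b$. The latter is also the law of $X_t^{-1}$. By \eqref{eq:gap}, for each fixed $q$ the matrix $\E U^{\otimes q}$ differs negligibly from its Haar value. Consequently, for $v=\Ad(U)a_e$, a vector $\xi\in\so(n)$ and a symmetric operator $Q$,
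\begin{equation}\label{eq:moments}
\E\ip\xi v^4\le\frac{C|\xi|^4}{N^2},\qquad
\E\Bigl(\ip v{Qv}-\frac{\Tr Q}N\Bigr)^2\le\frac{C\|Q\|_{\HS}^2}{n^3}.
\end{equation}
Indeed, under Haar measure $\ip\xi v=x^\top\xi y$ for a uniform orthonormal pair $x,y$, and the first bound follows from fourth moments on the sphere. For the second, the Poincar\'e inequality bounds the variance by $Cn^{-1}\E|Qv|^2$.

We need similar bounds in operator norm. Let $F$ be a matrix-valued polynomial in the entries $U_{ij}$. A \emph{flattening of order $k$} is formed from the Haar means of all $k$th partial derivatives of $F$, by adjoining each of the $k$ derivative indices $(i,j)$ to either the row index or the column index. Let $\sigma_k$ be the largest norm of such a matrix.

\begin{lemma}\label{lem:flat}
Fix $\gamma>0$. Let $F$ be homogeneous of degree four, with dimensions and coefficients at most $n^C$, and let $\bar F$ be its Haar mean. With probability at least $1-n^{-10}$,
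\[
\|F(U)-\bar F\|\le n^\gamma\bigl(n^{-1}\sigma_2+n^{-2}\sigma_4\bigr)+n^{-10}.
\]
\end{lemma}

\begin{proof}
Work first under Haar measure. Huang and Tropp \cite{HT} show that a Poincar\'e inequality with constant $C/n$ implies, for symmetric matrix-valued $G$ and integers $q\ge1$,
\[
\E\Tr(G-\E G)^{2q}\le C_qn^{-q}\,\E\Tr\Bigl(\sum_e(L_eG)^2\Bigr)^q .
\]
The matrices $a_eU/\sqrt2$ are orthonormal in $\R^{n\times n}$, so $\sum_e(L_eG)^2\preceq2\sum_{ij}(\partial_{ij}G)^2$. Apply this to the symmetric dilation of $F$. With $\|F\|_{(q)}=(\E\Tr(F^\top F)^q)^{1/2q}$, we get
\[
\|F-\bar F\|_{(q)}\le C_qn^{-1/2}\bigl(\|F^{\rm row}\|_{(q)}+\|F^{\rm col}\|_{(q)}\bigr),
\]
where $F^{\rm row}$ and $F^{\rm col}$ adjoin one derivative index to the rows or to the columns. Center these two polynomials and repeat until they are constant. Haar moments of degrees one and three vanish, so
\[
\|F-\bar F\|_{(q)}\le C_qn^{C/q}(n^{-1}\sigma_2+n^{-2}\sigma_4).
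\]
The $2q$th power of the left side is the mean of a polynomial of bounded degree. It changes negligibly when $U$ has the law of $X_t$. Now take $q$ large and use Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:frames}
Fix $\gamma>0$, and let $\kappa\ge1$. Each of the following holds with probability at least $1-n^{-10}$.

\textup{(a)} Let $P$ be an orthogonal projection on $\so(n)$ of rank $x\ge b$. Let $w_1,\dots,w_m$, $m\le10b$, be unit vectors such that $\sum w_s\otimes w_s$ and its partial trace have norm at most $\kappa$. If $W$ has columns $\Ad(U)w_s$, then
\[
\Bigl\|W^\top PW-\frac xNW^\top W\Bigr\|\le n^\gamma\kappa\frac{\sqrt{bx}}N .
\]

\textup{(b)} Let $P_*$ be an orthogonal projection with $\|\T(P_*)\|\le\kappa$. Simultaneously for all orthogonal projections $P\preceq P_*$, with $x=\rank P$,
\[
\avg_e\Bigl(|P\Ad(U)a_e|^2-\frac xN\Bigr)^2\le n^{2\gamma}\kappa^2\frac x{N^2}.
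\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:flat} with $\gamma/2$, and omit absolute constants. View elements of $\so(n)$ as antisymmetric tensors with two legs. A flattening of order four is a sum of boundedly many tensor products, in which each of the four factors $U_{ij}$ sends both of its indices to the same side. In a flattening of order two, the other two factors are contracted using $\E U_{ij}U_{kl}=\delta_{ik}\delta_{jl}/n$. Contracting the two legs of an antisymmetric tensor gives zero. For other contractions we use
\begin{equation}\label{eq:contract}
\Bigl\|\sum_cA_c\otimes B_c\Bigr\|\le\Bigl\|\sum_cA_cA_c^\top\Bigr\|^{1/2}\Bigl\|\sum_cB_c^\top B_c\Bigr\|^{1/2}.
\end{equation}
In words, the contracted leg may be placed on the column side of one factor and on the row side of the other.

(a) Take $F=W^\top PW$, whose Haar mean is $(x/N)W^\top W$. The tensor $(w_s)_{ij}$ has norm at most $\sqrt\kappa$ if at most one leg lies on the same side as $s$, and norm $\sqrt m$ otherwise. Every flattening of $P$ has norm at most $\|P\|_{\HS}=\sqrt x$. If both copies of $w$ contribute $\sqrt m$, then $P$ appears as an ordinary operator and has norm $1$. Thus $\sigma_4\le m+\kappa\sqrt{bx}$.

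In order two, $P$ becomes $\T(P)$, whose Hilbert--Schmidt norm is at most $\sqrt{nx}$. The contracted copies of $w$ have norm at most $\kappa$, by \eqref{eq:contract} with each contracted leg placed opposite its index $s$. Thus $\sigma_2\le\kappa\sqrt{nx}/n$, and (a) follows.

(b) Let $(\xi_\alpha)$ be an orthonormal basis of the range of $P_*$. Taking the trace of $\T(P_*)$ shows that it has at most $n\kappa$ elements. Take
\[
F_{e,(\alpha,\beta)}=\ip{\xi_\alpha}{\Ad(U)a_e}\ip{\xi_\beta}{\Ad(U)a_e}.
\]
The tensor $(\xi_\alpha)_{ij}$ has norm at most $1$, $\sqrt\kappa$ or $\sqrt{n\kappa}$ when zero, one or two legs lie on the side of $\alpha$. Let $r$ be the number of legs on the row side. In order four, counting nonzero entries in rows and columns bounds the tensor $(a_e)_{ij}(a_e)_{kl}$ by $1$ for $r=0$, by $\sqrt n$ for $1\le r\le3$, and by $n$ for $r=4$. In these three cases the two copies of $\xi$ contribute at most $n\kappa$, $\sqrt n\kappa$ and $1$. Hence $\sigma_4\le n\kappa$.

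In order two, the tensor $(a_e^\top a_e)_{ik}$ has norm at most $\sqrt n$ for $r\le1$ and $n$ for $r=2$. By \eqref{eq:contract}, the tensor $(\xi_\alpha^\top\xi_\beta)_{ik}$ contributes at most $\sqrt n\kappa$ and $\sqrt\kappa$, respectively. Hence $\sigma_2\le\kappa$, and $\|F-\bar F\|\le n^\gamma\kappa/n$. Apply $F-\bar F$ to the vector $(\ip{\xi_\alpha}{P\xi_\beta})_{\alpha,\beta}$, whose squared norm is $x$.
\end{proof}

\section{The columns in a short window}\label{sec:local}

In this section and the next, $\gamma>0$ is a sufficiently small fixed number and $\delta=n^{-\gamma}$. In expressions such as $n^{C\gamma}$, the constant $C$ does not depend on $\gamma$.

\begin{definition}
Step $t$ is \emph{heavy} if $\max_{t-b\le s<t}|\alpha_{st}|\ge\delta$, and \emph{light} otherwise. The \emph{partner} of a heavy step is the latest $s$ attaining the maximum, and $r_t=(1-\alpha_{st}^2)^{1/2}$. Set
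\[
w_t=\begin{cases}(v_t-\alpha_{st}v_s)/r_t&\text{if $t$ is heavy and }r_t\ge n^{-5},\\ v_t&\text{otherwise.}\end{cases}
\]
\end{definition}

Each $w_t$ is a unit vector. By \eqref{eq:iso}, step $t$ is heavy with conditional probability at most $b/(\delta^2N)$ given $\F_{t-1}$. The scalar and matrix Freedman inequalities \cite{Tropp} then give the following, outside an event of negligible probability. Every interval of at most $10b$ steps before time $2N$ contains at most $n^{3\gamma}$ heavy steps, and on it
\begin{equation}\label{eq:window}
\Bigl\|\sum v_t\otimes v_t\Bigr\|\le n^\gamma,\qquad \Bigl\|\sum\T(v_t\otimes v_t)\Bigr\|\le n^\gamma .
\end{equation}
Here the summands have norm at most $1$, and their conditional means sum to $O(\log^2n)I$. It follows that \eqref{eq:window} holds for the vectors $w_t$ with $n^{4\gamma}$ in place of $n^\gamma$.

\begin{lemma}\label{lem:local}
Let $\mathcal W$ be an interval of at most $3b$ steps before time $2N$. The Gram matrix of the vectors $w_t$, for non-repeating $t\in\mathcal W$, can be written as $I+E_1+E_2$, where
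\[
\|E_1\|\le C\delta,\qquad \E\rank E_2\le n^{C\gamma-1}.
\]
Both matrices are determined by the updates up to the end of $\mathcal W$.
\end{lemma}

\begin{proof}
We discard at most $n^{C\gamma-1}$ indices in expectation and absorb their rows and columns into $E_2$. If the bounds above fail before the end of $\mathcal W$, we discard all indices. Note that $b^3/N^2\le n^{\gamma-1}$.

\emph{Step 1: two light indices.} Let $\mathsf L$ have entries $\mathsf L_{ts}=\alpha_{st}\mathbf 1_{s<t}$ for $s,t\in\mathcal W$, and let $\rho_t$ be the squared norm of row $t$. For light $t$,
\[
\rho_t^2\le\delta^2\rho_t+Y_t,\qquad
Y_t=\sum_{s\ne s'}\mathsf L_{ts}^2\mathsf L_{ts'}^2+\sum_{s<t-b}\mathsf L_{ts}^4 .
\]
The backward form of \eqref{eq:iso} and \eqref{eq:moments} give $\E Y_t\le Cb^2/N^2$. Discard $t$ if $Y_t>\delta^4$. The remaining light rows have $\rho_t\le2\delta^2$.

For $t<t'$ we have $(\mathsf L\mathsf L^\top)_{tt'}=\ip{Sv_t}{v_{t'}}$, where $S=\sum_{s\in\mathcal W,\,s<t}v_s\otimes v_s$. By \eqref{eq:iso}, its mean square is $\E\Tr S^2/N^2\le Cb/N^2$. So the off-diagonal part of $\mathsf L\mathsf L^\top$ has, in expectation, at most $C\delta^{-4}b^3/N^2$ eigenvalues of modulus above $\delta^2$. Apart from that many singular values, the matrix formed by the remaining light rows has norm at most $2\delta$. This treats the light--light block, whose off-diagonal part is a principal submatrix of $\mathsf L+\mathsf L^\top$.

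\emph{Step 2: a heavy index and an original column.} Fix $t\in\mathcal W$ and $t-b\le s<t$. For $u>s$, let $z^u_e$ be the coordinates of the unit vector $\Ad(X_{u-1})v_s$, so that $\alpha_{su}=z^u_{e_u}$. Put
\[
\lambda_u=1-\sum_e(z^u_e)^4,\qquad\text{so that}\quad\lambda_u\le2(1-\alpha_{su}^2).
\]
Step $u$ rotates the pairs of coordinates $\{e,e'\}$ that form a triangle with $e_u$, and fixes the other coordinates. Each such rotation increases $z_e^4+z_{e'}^4$ by at most $2z_e^2z_{e'}^2$. A given pair is rotated for at most one value of $e_u$. Therefore
\[
\E[(\lambda_u-\lambda_{u+1})_+\mid\F_{u-1}]\le\frac{\lambda_u}N,\qquad
\E[\alpha_{su}^2(1-\alpha_{su}^2)\mid\F_{u-1}]=\frac{\lambda_u}N .
\]
With the convention $0/0=0$, define
\[
Z^+=\sum_{s<u<t}\frac{(\lambda_u-\lambda_{u+1})_++\alpha_{su}^2(1-\alpha_{su}^2)}{\lambda_u}.
\]
Let $Z^-$ be the same quantity in reversed time, following $v_t$ from $t$ back to $s$. Let $y$ be the normalization of $v_t-\alpha_{st}v_s$, or $0$ if that vector vanishes, and put
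\[
Z_{st}=Z^++Z^-+\sum_{u\in\mathcal W\setminus[s,t]}\ip y{v_u}^2 .
\]
Using \eqref{eq:iso} in both directions gives $\E[\alpha_{st}^2Z_{st}]\le Cb/N^2$. Discard a heavy $t$ if $Z_{st}>\delta^8$ for its partner $s$, or if $|\sin2\theta_u|<n^{-4}$ for some $u\in[t-b,t)$. The expected number discarded is at most $C\delta^{-10}b^3/N^2$.

Now let $t$ be a remaining heavy, non-repeating index with partner $s$. The sequence $\lambda_u$ is zero until the first plane that shares exactly one coordinate with $e_s$. That step makes it $\frac12\sin^22\theta$, where $\theta$ is the angle of the step. Such a step occurs before $t$, since otherwise $\alpha_{st}\neq0$ would force $t$ to be repeating. As $Z^+\le1/4$, we have $\lambda_u\le\frac43\lambda_t\le3r_t^2$ for all $s<u\le t$. In particular $r_t\ge n^{-5}$, so $w_t=y$.

Let $s<u<t$. If $\lambda_u=0$, then $\alpha_{su}=0$, because otherwise $v_u=v_s$ and $s$ would not be the latest maximizer. If $\lambda_u>0$, then $\alpha_{su}^2\le2Z^+\le1/2$. The definition of $Z^+$ now gives
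\[
\sum_{s<u<t}\alpha_{su}^2\le6r_t^2Z^+ .
\]
The same argument gives $\sum_{s<u<t}\alpha_{ut}^2\le6r_t^2Z^-$; the case $\lambda=0$ now uses that $t$ is non-repeating. Since $\ip y{v_u}^2\le2(\alpha_{su}^2+\alpha_{ut}^2)/r_t^2$ and $\ip y{v_s}=0$,
\[
\sum_{u\in\mathcal W,\ u\ne t}\ip{w_t}{v_u}^2\le C\delta^8 .
\]
There are at most $\delta^{-3}$ heavy indices, so the heavy--light block has norm at most $C\delta$.

\emph{Step 3: two heavy indices.} Put $\zeta=\delta^4$. Fix $u$, condition on $\F_{u-1}$, and let $y$ be a unit vector. Assume \eqref{eq:window} for the preceding $b$ steps. We claim that at most $n^{C\gamma}$ values of $e_u$ make $u$ heavy with $r_u\ge n^{-5}$ and $|\ip y{w_u}|\ge\zeta$. Write $s$ for the partner of $u$.

If $r_u\ge\zeta/4$, then $|\ip y{v_u}|$ or $|\ip y{v_s}|$ is at least $\zeta^2/8$. The first happens for at most $64\zeta^{-4}$ planes. By \eqref{eq:window}, the second happens for at most $64\zeta^{-4}n^\gamma$ values of $s$, and each $s$ is the partner for at most $\delta^{-2}$ planes.

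Suppose $r_u<\zeta/4$, and take coordinates in the basis $\Ad(X_{u-1}^{-1})a_e$. The vectors $v_u$ and $v_s$ generate rotations of two-dimensional subspaces of $\R^n$. If these have principal angles $\varphi_1,\varphi_2$, then $|\alpha_{su}|=\cos\varphi_1\cos\varphi_2$. The part of $v_s$ on planes disjoint from $e_u$ has norm $\sin\varphi_1\sin\varphi_2\le r_u^2$. Also $\ip{w_u}{v_u}=r_u$. So, up to an error of norm $2r_u<\zeta/2$, the vector $w_u$ is supported on planes that share one coordinate with $e_u$. Thus $e_u$ contains a coordinate $i$ with $\sum_{e\ni i}y_e^2\ge\zeta^2/8$. There are at most $16\zeta^{-2}$ such coordinates. By the second bound in \eqref{eq:window}, each lies in at most $n^\gamma\delta^{-2}$ planes that make $u$ heavy. This proves the claim.

Apply the claim with $y=w_t$ for each earlier heavy $t\in\mathcal W$, and discard $u$ if $e_u$ takes one of these values. This costs at most $n^{C\gamma}b/N$ indices in expectation. The remaining off-diagonal heavy--heavy entries are at most $\delta^4$, so they form a matrix of norm at most $\delta$.
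\end{proof}

\section{Non-degeneracy of the covariance}\label{sec:cov}

\subsection{Adding blocks of columns}

Divide time into blocks of $b$ steps, and let $m$ be the largest integer with $N-mb\ge n^{1+20\gamma}$. For $j\le m$, let $W_j$ have as columns the vectors $w_t$ with $t$ non-repeating in block $j$. Apply Lemma~\ref{lem:local} to blocks $j-2,j-1,j$. Let the columns of $O_j$ be an orthonormal basis of the coefficient vectors that are supported on block $j$ and annihilated by $E_2$. Then $V_j=W_jO_j$ is $\F_{jb}$-measurable, and
\begin{equation}\label{eq:orth}
\|V_i^\top V_j-\mathbf 1_{i=j}I\|\le C\delta\qquad(|i-j|\le2).
\end{equation}
The total number $\Theta$ of columns lost in passing from the $W_j$ to the $V_j$ satisfies $\E\Theta\le n^{C\gamma}$.

Put $A_j=[V_1\ \cdots\ V_j]$, which has at least $\ell_{jb}-\Theta$ columns. Let $P_j$ project onto the orthogonal complement of its range, and let $x_j=\rank P_j\ge N-jb$. For $j\le0$, take $A_j$ empty and $P_j=I$. Write $A^+$ for the pseudoinverse of $A$.

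\begin{lemma}\label{lem:bulk}
There is an event $\mathcal G$ of probability $1-O(n^{-8})$ on which $A_m$ has full column rank, and
\[
\E\bigl[\|A_j^+\|_{\HS}^2;\mathcal G\bigr]\le N\Bigl(\frac N{N-jb}\Bigr)^{10}\qquad(j\le m).
\]
\end{lemma}

\begin{proof}
For $t$ in blocks $l+3,\dots,l+6$, the vector $\Ad(X_{(l+1)b})w_t$ depends only on updates after block $l+1$. The projection $P_l$ depends only on updates before that block. We may therefore apply Lemma~\ref{lem:frames}(a), with the randomness of block $l+1$ and $\kappa=n^{4\gamma}$. With probability $1-O(n^{-8})$, for all $l$ and all $i,i'\le m$ in $\{l+3,\dots,l+6\}$,
\begin{equation}\label{eq:far}
\Bigl\|V_i^\top P_lV_{i'}-\frac{x_l}NV_i^\top V_{i'}\Bigr\|\le\delta^2\frac{x_l}N .
\end{equation}
Call this event $\mathcal G$. Consecutive values of $x_l$ differ by at most $b\le\delta^2x_l$.

Let $\Pi_j=P_{j-1}-P_j$, the projection onto the range of $P_{j-1}V_j$. We show by induction on $j$ that, on $\mathcal G$,
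\begin{equation}\label{eq:near}
\|\Pi_jV_i\|\le C_1\delta\sqrt{x_j/N}\qquad(j<i\le\min(j+4,m)).
\end{equation}
For $i\ge j+3$, subtract \eqref{eq:far} with $l=j$ from \eqref{eq:far} with $l=j-1$. For $j\le i\le j+2$, we have
\begin{align}
V_j^\top P_{j-1}V_i&=V_j^\top P_{j-3}V_i-\sum_{l=j-2}^{j-1}(\Pi_lV_j)^\top\Pi_lV_i\notag\\
&=\frac{x_j}N\bigl(\mathbf 1_{i=j}I+O(\delta+C_1^2\delta^2)\bigr),\label{eq:schur}
\end{align}
by \eqref{eq:orth}, \eqref{eq:far} and the induction hypothesis. In particular $\Sigma_j=V_j^\top P_{j-1}V_j$ is close to $(x_j/N)I$. Since $\|\Pi_jV_i\|=\|\Sigma_j^{-1/2}V_j^\top P_{j-1}V_i\|$, this proves \eqref{eq:near} for a large absolute constant $C_1$.

Put $F_j=\Sigma_{j-1}^{-1}V_{j-1}^\top P_{j-2}V_j$. Let $\mathcal G_j\in\F_{jb}$ be the event that
\[
\Sigma_i\succeq\frac{N-ib}{2N}I\quad\text{and}\quad\|F_i\|\le\frac14\qquad\text{for all }i\le j .
\]
By \eqref{eq:schur}, $\mathcal G\subseteq\mathcal G_m$. On $\mathcal G_j$ the matrix $A_j$ has full column rank. With $T_j=\|A_j^+\|_{\HS}^2$ and $G_j=A_{j-1}^+V_j$, block inversion gives
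\begin{equation}\label{eq:block}
T_j=T_{j-1}+\Tr\bigl[(I+G_j^\top G_j)\Sigma_j^{-1}\bigr],\qquad
G_j=\begin{bmatrix}A_{j-2}^+V_j-G_{j-1}F_j\\ F_j\end{bmatrix}.
\end{equation}
The law of the updates is invariant under conjugation by signed permutations, and the only operators on $\so(n)$ invariant under this group are scalar. Hence $\E[w_t\otimes w_t\mid\F_{(j-2)b}]=I/N$ for $t$ in block $j$, and
\[
\E\bigl[\|A_{j-2}^+V_j\|_{\HS}^2\mid\F_{(j-2)b}\bigr]\le bT_{j-2}/N .
\]
Let $y_j=N+\max_{i\le j}\E[T_i;\mathcal G_i]$ and $g_j=\E[\|G_j\|_{\HS}^2;\mathcal G_j]$. The second identity in \eqref{eq:block} gives $g_j\le3by_{j-2}/N+\frac3{16}g_{j-1}$, so $g_j\le4by_{j-1}/N$. The first then gives
\[
y_j\le\Bigl(1+\frac{10b}{N-jb}\Bigr)y_{j-1}\le\Bigl(\frac{N-(j-1)b}{N-jb}\Bigr)^{10}y_{j-1}. \qedhere
\]
\end{proof}

We record a consequence for Section~\ref{sec:scales}. For fixed $\eps>0$, all $t\le(1-\eps)N$ and all $\eta>0$,
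\begin{equation}\label{eq:resolvent}
\E\bigl(\Tr\eta(M_t+\eta I)^{-1}-(N-t)\bigr)_+\le C_\eps\eta N+Cn^{3/2}.
\end{equation}
To see this, take $j=\lfloor t/b\rfloor$ and let $\gamma$ be a small absolute constant. We have $A_jA_j^\top\preceq\sum_{s\le t}w_s\otimes w_s$. The right side is at most $M_t$ plus a positive matrix whose rank is at most the number of heavy steps. On $\mathcal G$, the trace in \eqref{eq:resolvent} is therefore at most that number plus $x_j+\eta T_j$, and $x_j\le N-\ell_{jb}+\Theta$. The number of heavy steps, the number of repeating steps, and $\Theta$ all have expectation $O(n^{3/2})$.

\subsection{The last columns}

Let $t_*=(m-1)b$. We first show that the missing directions at time $t_*$ are spread out over $\R^n$.

\begin{lemma}\label{lem:spread}
With probability $1-o(1)$, we have $\|\T(P_{m-1})\|\le n^{C\gamma}$.
\end{lemma}

\begin{proof}
Let $Q_t$ project onto $\ker M_t$, and put $\Gamma_t=\T(Q_t)$. On $\mathcal G$, the projection $P_{m-1}-Q_{t_*}$ has rank at most $\Theta$. So it suffices to bound $\Gamma_{t_*}$.

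By Lemma~\ref{lem:bulk}, with probability $1-o(1)$ we have $\rank Q_t\le N-t+n^{1+\gamma}$ for all $t\le t_*$. Put $y_t=(1+\delta)(N-t)$, and let $\mathcal A_t\in\F_{t-1}$ be the event
\[
\max_e|Q_{t-1}\Ad(X_{t-1}^{-1})a_e|^2\le y_t/N .
\]
This is automatic for $t\le b+1$. For larger $t$, use $Q_{t-1}\preceq Q_{t-1-b}$ and apply Lemma~\ref{lem:frames}(a) to each single vector $a_e$. A union bound shows that all $\mathcal A_t$, $t\le t_*$, hold with probability $1-o(1)$.

Set $Z_t=(N/y_t)\T(Q_{t-1}v_t\otimes Q_{t-1}v_t)$. On $\mathcal A_t$,
\[
\Gamma_t\preceq\Gamma_{t-1}-Z_t,\qquad0\preceq Z_t\preceq I,\qquad\E[Z_t\mid\F_{t-1}]=\Gamma_{t-1}/y_t .
\]
For $0\le\lambda\le\delta$ we have $e^{-\lambda Z_t}\preceq I-\lambda(1-\delta)Z_t$. The Golden--Thompson inequality gives, on $\mathcal A_t$,
\[
\E[\Tr e^{\lambda\Gamma_t}\mid\F_{t-1}]\le\Tr\exp\Bigl(\lambda\Bigl(1-\frac{1-\delta}{y_t}\Bigr)\Gamma_{t-1}\Bigr).
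\]
Iterate backwards from $\lambda=\delta$. The product of the factors $1-(1-\delta)/y_t$ is at most $C(N-t_*)/N$, and $\Gamma_0=(n-1)I$. Thus
\[
\E\Bigl[\Tr e^{\delta\Gamma_{t_*}};\bigcap_{t\le t_*}\mathcal A_t\Bigr]\le n\exp(C\delta n^{20\gamma}),
\]
and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
By Lemmas~\ref{lem:spread} and~\ref{lem:frames}(b), there is $\Lambda=n^{C\gamma}$ such that the following holds with probability $1-o(1)$. For all $mb<t\le2N$ and all orthogonal projections $P\preceq P_{m-1}$, with $x=\rank P$,
\begin{equation}\label{eq:variance}
\avg_e\Bigl(|P\Ad(X_{t-1}^{-1})a_e|^2-\frac xN\Bigr)^2\le\frac{\Lambda x}{N^2}.
\end{equation}
For each $t$ this is an $\F_{t-1}$-measurable condition. We run the following procedure on $\mathcal G_m$ and stop it if the condition fails or time $2N$ is reached.

Start at time $mb$ with $A=A_m$. Let $P$ project onto the orthogonal complement of the range of the current $A$, and let $x=\rank P$. Append $v_t$ to $A$ if $|Pv_t|^2\ge x/(2N)$, and reject it otherwise. Continue until $x=x_*:=\lceil8\Lambda\rceil$.

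By \eqref{eq:variance}, a step is rejected with probability at most $4\Lambda/x\le1/2$. So the expected number of rejections is at most $C\Lambda\log n$. An acceptance increases $T=\|A^+\|_{\HS}^2$ by $(1+|A^+v_t|^2)/|Pv_t|^2$. At each value of $x$ there are at most two attempts on average, and $|A^+v_t|^2$ has conditional mean $T/N$. Hence $\E(T+N)$ grows by a factor at most $1+4/x$ at that value. With Lemma~\ref{lem:bulk}, the procedure reaches $x=x_*$ with $T\le n^C$, with probability $1-o(1)$.

Now keep $P$ fixed, and let $J'$ consist of the next $k=x_*^3$ columns. By \eqref{eq:variance}, $\E[|Pv_t|^4\mid\F_{t-1}]\le2x_*^2/N^2$. The martingale $PJ'J'^\top P-(k/N)P$ therefore has mean squared Hilbert--Schmidt norm at most $2kx_*^2/N^2$. Thus $PJ'J'^\top P\succeq(k/2N)P$ with probability $1-o(1)$.

Let $t$ be the time now reached. We have $A=J_tS$ with $\|S\|\le n^C$. For a unit vector $\xi$, it follows that
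\[
|J_t^\top\xi|\ge n^{-C}|(I-P)\xi|,\qquad
|J_t^\top\xi|\ge\sqrt{k/2N}\,|P\xi|-\sqrt k\,|(I-P)\xi| .
\]
Together these give $M_t\succeq n^{-C_0}I$ with $C_0$ absolute. Moreover, $\ell_t$ is at most $N+\Theta+k$ plus the number of rejections. So $\ell_t\le N+n^{C\gamma}$ with probability $1-o(1)$. Choose $\gamma$ with $C\gamma<\eps$, and use that $\ell_t$ and $M_t$ increase with $t$.
\end{proof}

\section{The entropy dissipated by one step}\label{sec:entropy}

For a smooth positive density $p$ with respect to $\mu$, put $f=\log p$ and
\begin{align*}
\Ent(p)&=\int fp\,d\mu,&\I(p)&=\int|\nabla f|^2p\,d\mu,\\
\mathcal E(p)&=\int f(p-Kp)\,d\mu,&\B(p)&=\int\|\Hess f\|_{\HS}^2\,p\,d\mu .
\end{align*}
We begin with standard facts about the heat flow.

\begin{lemma}\label{lem:heat}
Let $p=H_\tau\nu$ for a probability measure $\nu$. Then
\begin{gather}
\partial_\tau\Ent(p)=-\I(p),\qquad\partial_\tau\I(p)=-2\B(p)-(n-2)\I(p),\label{eq:bochner}\\
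|\nabla f|^2\le\frac N{2\tau}+\frac{\Delta p}p,\qquad\I(p)\le\frac N{2\tau},\qquad\tau|\nabla f|^2\le\sup f-f,\label{eq:liyau}\\
\int\frac{(\Delta p)^2}p\,d\mu\le\frac{2N}{\tau^2}.\label{eq:laplace}
\end{gather}
\end{lemma}

\begin{proof}
Equations \eqref{eq:bochner} are the de Bruijn and Bochner identities \cite{BGL}. The group has nonnegative sectional curvature and parallel Ricci tensor, so Hamilton's matrix Harnack inequality \cite{Hamilton} gives $\Hess f\succeq-I/(2\tau)$. Taking the trace and then integrating gives the first two bounds in \eqref{eq:liyau}. The third follows by moving along a geodesic for a distance $2\tau|\nabla f|$ in the direction of the gradient.

The integrated Bochner formula for the measure $p\,d\mu$ reads
\[
\int\frac{(\Delta p)^2}p\,d\mu=-\frac12\partial_\tau\I(p)-\int\Hess f(\nabla f,\nabla f)\,p\,d\mu\le-\frac12\partial_\tau\I(p)+\frac{\I(p)}{2\tau}.
\]
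The left side is nonincreasing in $\tau$, by convexity of $(x,y)\mapsto x^2/y$. Averaging over $[\tau/2,\tau]$ gives \eqref{eq:laplace}.
\end{proof}

The factor $\log n$ comes from the following one-dimensional lemma.

\begin{lemma}\label{lem:circle}
Let $f$ be a smooth periodic function, write $\langle\cdot\rangle$ for the average over a period, and assume $\langle e^f\rangle=1$. Suppose that $\langle e^f|f''+\varrho|\rangle\le\beta\varrho$ for some $\varrho>0$ and some sufficiently small $\beta>0$. Then
\[
\langle(e^f-1)f\rangle\ge c\log(1/\beta).
\]
\end{lemma}

\begin{proof}
Rescale the variable so that $\varrho=1$. Write $\E$ and $\Prob$ for averages with weight $e^f$. Put $S=f'$, $h=\frac12\log(1/\beta)$ and $a=\sqrt{8h}$. For Lipschitz $\psi$ with $0\le\psi'\le1$, integration by parts gives
\[
\E[S\psi(S)]=-\E[\psi'(S)f'']\le\E\psi'(S)+\beta .
\]
Taking $\psi(x)=\operatorname{sgn}(x)(|x|-y)_+$ yields
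\begin{equation}\label{eq:stein}
\E[|S|(|S|-y)_+]\le\Prob(|S|>y)+\beta .
\end{equation}
For $y\ge a$, it follows that $\Prob(|S|>y+2/a)\le\frac12(\Prob(|S|>y)+\beta)$. Iterating $\lfloor a^2/2\rfloor$ times gives $\Prob(|S|>2a)\le2\beta$. Then \eqref{eq:stein} gives $\E[S^2;|S|>4a]\le6\beta$.

Now let $\psi(x)$ be $x$ truncated to $[-4a,4a]$. Choose a smooth $\chi$ with $\chi=0$ on $(-\infty,-h]$, $\chi=1$ on $[-h/2,\infty)$, and $0\le\chi'\le4/h$. By periodicity,
\[
\langle\chi'(f)S\psi(S)\rangle=-\langle\chi(f)\psi'(S)f''\rangle .
\]
Both integrands vanish unless $1\le e^he^f$, and $e^h\beta=\sqrt\beta$. Let $q=\langle\mathbf 1_{f<-h/2}\rangle$. The left side is at most $(4/h)(4a)^2q+C\sqrt\beta=512q+C\sqrt\beta$. The right side is at least $1-q-C\sqrt\beta$. Hence $q\ge10^{-3}$. Finally, $(e^f-1)f$ is nonnegative, and is at least $h/4$ where $f<-h/2$.
\end{proof}

\begin{proposition}\label{prop:dissipation}
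Let $\tilde p=H_\tau\nu$, $p=K^b\tilde p$ and $g=\I(\tilde p)-\I(Kp)$. For every $r>0$,
\begin{align*}
\I(p)\le{}&\frac{Cr}{\tau\log n}\mathcal E(p)+\frac1\tau\int(\tau|\nabla\log p|^2-r)_+\,p\,d\mu\\
&+Cn^{1/10}\Bigl(g+\sqrt{g\,\I(p)}+\sqrt{n\B(\tilde p)}+\frac n\tau\Bigr).
\end{align*}
\end{proposition}

\begin{proof}
Let $\tilde Y$ have density $\tilde p$, let $U$ be an independent copy of $X_b$, and put $Y=U\tilde Y$. Write $f=\log p$, $\tilde f=\log\tilde p$ and $u_e=\Ad(U^{-1})a_e$. We evaluate $f$ at $Y$ and $\tilde f$ at $\tilde Y$. Differentiating $p(y)=\E\tilde p(U^{-1}y)$ gives
\begin{equation}\label{eq:posterior}
L_ef=\E[L_{u_e}\tilde f\mid Y],\qquad
L_e^2f=\E[L_{u_e}^2\tilde f\mid Y]+\Var(L_{u_e}\tilde f\mid Y).
\end{equation}
The conditional variances sum over $e$ to $\E[|\nabla\tilde f|^2\mid Y]-|\nabla f|^2$. This has mean $\I(\tilde p)-\I(p)$, which is at most $g$ because $K$ decreases $\I$. By \eqref{eq:moments},
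\begin{equation}\label{eq:hessian}
\E|L_{u_e}^2\tilde f-\Delta\tilde f/N|\le C\sqrt{n\B(\tilde p)}/N .
\end{equation}
Since $\Delta\tilde f=\Delta\tilde p/\tilde p-|\nabla\tilde f|^2$, these facts and \eqref{eq:laplace} give
\begin{equation}\label{eq:curvature}
\sum_e\E\bigl|L_e^2f+|\nabla f|^2/N\bigr|\le C\bigl(g+\sqrt{n\B(\tilde p)}+n/\tau\bigr).
\end{equation}

Put $\varrho_e=|\nabla\log K_ep|^2/N$, which is constant on each $e$-circle. The vector $\nabla\log K_ep$ is the conditional mean of $\nabla f$ given the $e$-circle through $Y$. By convexity of $\I$,
\[
\avg_e\E|\nabla f-\nabla\log K_ep|^2=\I(p)-\avg_e\I(K_ep)\le\I(p)-\I(Kp)\le g .
\]
Hence $\I(p)\le g+\sum_e\E\varrho_e$. By Cauchy--Schwarz, we may also replace $|\nabla f|^2/N$ by $\varrho_e$ in \eqref{eq:curvature}, at the cost of adding $2\sqrt{g\I(p)}$.

We now split
\[
\varrho_e=\Bigl(\varrho_e-\frac r{N\tau}\Bigr)_++\min\Bigl(\varrho_e,\frac r{N\tau}\Bigr).
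\]
By Jensen's inequality, the first terms together contribute at most the integral term in the statement. For the second, normalize $p$ to have mean one on a given $e$-circle, and let $\mathcal E_\circ$ be the quantity in the conclusion of Lemma~\ref{lem:circle}. Then $\avg_e\E\mathcal E_\circ=\mathcal E(p)$. Apply that lemma with $\beta=n^{-1/10}$. On each circle, either $\mathcal E_\circ\ge c\log n$, or $\varrho_e$ is at most $n^{1/10}$ times the conditional mean of $|L_e^2f+\varrho_e|$. Thus
\[
\E\min\Bigl(\varrho_e,\frac r{N\tau}\Bigr)\le\frac{Cr}{N\tau\log n}\E\mathcal E_\circ+n^{1/10}\E|L_e^2f+\varrho_e| .
\]
Summing over $e$ proves the proposition.
\end{proof}

\section{Mixing at polynomial scales}\label{sec:scales}

\subsection{The size of the score}

The next lemma allows us to take $r=N-t$ in Proposition~\ref{prop:dissipation} at fine scales.

\begin{lemma}\label{lem:score}
Fix $\eps>0$. Let $t\le(1-\eps)N$, and let $p$ be any mixture of the densities $H_\tau\Law(X_{t'})$ with $t'\ge t$. For all $\eta>0$,
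\[
\int\bigl(\tau|\nabla\log p|^2-(N-t)\bigr)_+p\,d\mu\le C_\eps\eta N+Cn^{3/2}+C\tau n^3\eta^{-2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:score} and Jensen's inequality, we may take $p$ to be the density of $Y=ZX_t$, where $Z$ is independent of the walk and has the heat kernel $k_\tau$ as its density. Condition on the planes, and put
\[
G=J_t^\top(M_t+\eta I)^{-1},\qquad Q=\eta(M_t+\eta I)^{-1}.
\]
Every $a\in\so(n)$ splits as $a=J_tGa+Qa$. We differentiate in the first direction by varying the angles, and in the second by varying $Z$. Integrating by parts in each, and averaging over the planes, gives
\[
\nabla\log p(Y)=\E[D+Q\zeta\mid Y],
\]
where $\ip Da=\operatorname{div}_\theta(Ga)$ and $\zeta=\Ad(X_t^{-1})\nabla\log k_\tau(Z)$.

A vector field $u$ on the torus satisfies
\[
\E(\operatorname{div}u)^2=\sum_{s,s'}\E\,\partial_su_{s'}\,\partial_{s'}u_s\le\sum_s\E|\partial_su|^2 .
\]
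Differentiating $G$ gives $\|\partial_sG\|_{\HS}\le3\eta^{-1}\|\partial_sJ_t\|_{\HS}$. Also $\partial_sv_{s'}=-[v_s,v_{s'}]\mathbf 1_{s<s'}$, whose mean square is at most $2n/N$ by \eqref{eq:iso}. Thus $\E|D|^2\le Cn^3\eta^{-2}$.

The heat kernel is a class function, so $\zeta$ is independent of the walk and has an $\Ad$-invariant law. On each adjoint orbit, $|Q\zeta|^2$ has mean $|\zeta|^2\Tr Q^2/N$. Its variance is at most $C|\zeta|^4/n$ by the Poincar\'e inequality. Now \eqref{eq:liyau} and \eqref{eq:laplace}, applied to $k_\tau$, give
\[
\E(2\tau|Q\zeta|^2-\Tr Q)_+\le Cn^{3/2}.
\]
The lemma follows from Jensen's inequality, the bound $|D+Q\zeta|^2\le2|D|^2+2|Q\zeta|^2$, and \eqref{eq:resolvent}.
\end{proof}

\subsection{Reducing the entropy below the dimension}

We use the following observation twice. If $Y$ has density $p$ and $R$ is an independent update, then $\Ent(p)-\Ent(Kp)$ is the mutual information between $R$ and $RY$. By data processing, it cannot increase when $Y$ is multiplied on the right by an independent factor. In particular, it is nonincreasing under the heat flow.

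\begin{lemma}\label{lem:reduce}
There is an absolute $c>0$ with the following property. For every $B\ge1$ there are $\eps>0$ and, for large $n$, a time $t\le(1-\eps)N$ such that
\[
\Ent\bigl(H_{n^{-B}}\Law(X_t)\bigr)\le n^{2-c}.
\]
\end{lemma}

\begin{proof}
Let $\Xi$ be an independent delay with $\Prob(\Xi=j)=n^{-1}(1-n^{-1})^j$ for $j\ge0$. Put $p_{t,\tau}=H_\tau\Law(X_{t+\Xi})$. These densities satisfy $Kp\le p/(1-n^{-1})$, and therefore
\begin{equation}\label{eq:delay}
\mathcal E(p)=\Ent(p)-\Ent(Kp)+\int Kp\log\frac{Kp}p\,d\mu\le\Ent(p)-\Ent(Kp)+\frac2n .
\end{equation}
For $0\le k\le k_2:=\lceil B\log n\rceil$, set
\[
\tau_k=e^{-k}n^{-1}\log^2n,\qquad D_k(t)=\Ent(p_{t,\tau_k}).
\]
Lemma~\ref{lem:heat} gives $D_0(t)\le1$ and $D_k(t)\le1+kN/2$. The observation above shows that $D_k(t)-D_k(t+1)$ is nonincreasing in $t$. It is thus at most $C_B\log n$ for $t\ge N/5$.

For $t\ge N/4$, apply Proposition~\ref{prop:dissipation} with $\tilde p=p_{t-b,\tau}$, and integrate over $\tau\in[\tau_k,\tau_{k-1}]$. By \eqref{eq:bochner} and \eqref{eq:liyau},
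\begin{gather*}
\int g\,d\tau\le D_k(t-b)-D_k(t+1)\le C_Bb\log n,\\
\int\I(p)\,d\tau\le N,\qquad\int\sqrt{n\B(\tilde p)}\,d\tau\le Cn^{3/2}.
\end{gather*}
So the last line of the proposition integrates to $o(n^{1.7})$. Using \eqref{eq:delay} and monotonicity in $\tau$, we obtain
\begin{equation}\label{eq:recursion}
D_k(t)-D_{k-1}(t)\le\frac{C_2r_t}{\log n}\bigl(D_k(t)-D_k(t+1)\bigr)+\omega,
\end{equation}
with $C_2\ge1$ absolute, in the two cases below. Put $c_2=1/(16C_2)$ and $k_1=\lceil c_2\log n\rceil$.

\smallskip
(i) For all $k\ge1$, we may take $r_t=N$ and $\omega=n^{1.7}$, by \eqref{eq:liyau} and \eqref{eq:laplace}.

(ii) For $k>k_1$ and $t\le(1-\eps)N$, we may take $r_t=N-t$ and $\omega=Nn^{-c_2/5}$, by Lemma~\ref{lem:score} with $\eta=n^{-c_2/4}$.
\smallskip

Suppose that \eqref{eq:recursion} holds for $k>k_0$ on a time interval $[t_0,t_1]$, and that $D_{k_0}(t_0)\le\omega$. Put $a_t=\log n/(C_2r_t)$ and $u_k(t)=(D_k(t)-(k-k_0+1)\omega)_+$. Then $u_{k_0}=0$ and
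\[
u_k(t+1)\le(1-a_t)u_k(t)+a_tu_{k-1}(t).
\]
The sum $\sum_{k=k_0}^{k_2}2^{-k}u_k(t)$ is initially at most $CN$, and is multiplied by at most $1-a_t/2$ at each step. Therefore
\begin{equation}\label{eq:solved}
D_k(t_1)\le(k+1)\omega+C2^kN\exp\Bigl(-\frac12\sum_{t_0\le t<t_1}a_t\Bigr).
\end{equation}

First use (i) with $k_0=0$ on $[N/4,N/2]$. The exponential is $O(n^{-2c_2})$, so $D_{k_1}(N/2)\le Nn^{-c_2/5}$. Next use (ii) with $k_0=k_1$ on $[N/2,(1-\eps)N]$. Here
\[
\sum_ta_t=(1+o(1))\frac{\log n}{C_2}\log\frac1{2\eps}.
\]
If $\eps$ is small in terms of $B$, then \eqref{eq:solved} gives $D_{k_2}(t_1)\le Nn^{-c_2/6}$ at $t_1=(1-\eps)N$. Note that $\tau_{k_2}\le n^{-B}$.

It remains to remove the delay. Conditioning on $\Xi$ raises the relative entropy on average by at most the Shannon entropy of $\Xi$, which is $O(\log n)$. The conditional relative entropy is nonincreasing in $\Xi$, and $\Prob(\Xi\le n)\ge1/2$. So the lemma holds with $t=t_1+n$, after halving $\eps$.
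\end{proof}

\subsection{From small entropy to equilibrium}

\begin{lemma}\label{lem:warm}
Fix $c\in(0,1)$ and $B\ge1$. If $\Ent(\nu)\le n^{2-c}$, $t\ge C_cN/\log n$ and $\tau\ge C_cn^{-B}$, then $\|H_\tau K^t\nu-\mu\|_{\TV}=o(1)$.
\end{lemma}

\begin{proof}
Let $s=\lfloor N/\log n\rfloor$, and suppose $\Ent(\nu)\le D$, where $1\le D\le n^{2-c}$. Condition $\nu$ on the set where its density is at most $n^D$. By Markov's inequality this changes $\nu$ by $O(1/\log n)$ in total variation. The new density $\nu'$ is at most $e^r$, where $r=2D\log n$. We claim that
\begin{equation}\label{eq:round}
\Ent(H_{n^{-B}}K^s\nu')\le n^{-c/7}(D+n).
\end{equation}

There is $t\in[b,s)$ such that $p=H_\tau K^t\nu'$ satisfies $\Ent(p)-\Ent(Kp)\le h:=2r/s$ for $\tau=n^{-B}$, and hence for all larger $\tau$. By convexity of $\Ent$ and Pinsker's inequality,
\[
\avg_e\|p-K_ep\|_1\le\sqrt{2h}.
\]
Let $\tilde p=H_\tau K^{t-b}\nu'$, and use the notation of the proof of Proposition~\ref{prop:dissipation}. The last bound in \eqref{eq:liyau} gives $\E|\nabla\tilde f|^4\le Cr^2/\tau^2$. From \eqref{eq:moments}, \eqref{eq:laplace}, \eqref{eq:posterior} and \eqref{eq:hessian},
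\[
\E(L_ef)^4\le\frac{Cr^2}{N^2\tau^2},\qquad
\avg_e\|L_e^2p\|_1\le\frac{CA}N,\qquad A:=\sqrt{n\B(\tilde p)}+\frac{r+n}\tau .
\]
Taylor's formula along circles gives $\|L_ep\|_1\le2\theta^{-1}\|p-K_ep\|_1+\theta\|L_e^2p\|_1$ for all $\theta>0$. Averaging over $e$ and optimizing $\theta$, we get $(\avg_e\E|L_ef|)^2\le C\sqrt hA/N$. By H\"older's inequality,
\[
\I(p)\le N\bigl(\avg_e\E|L_ef|\bigr)^{2/3}\bigl(\avg_e\E(L_ef)^4\bigr)^{1/3}\le Ch^{1/6}A .
\]
Since $\I(\tilde p)\le Cr/\tau$, \eqref{eq:bochner} shows that the integral of $A$ over $[\tau,e\tau]$ is at most $C(r+n)$. Only $C_B\log n$ such intervals are needed to reach $\tau=n^{-1}\log^2n$, where the entropy is at most $1$. As $h\le Cn^{-c}\log^2n$, this proves \eqref{eq:round}.

After a bounded number of rounds, depending only on $c$, the law is within $o(1)$ of a measure with entropy at most $3n^{1-c/7}$. Truncate once more to get a density at most $\exp(n^{1-c/8})$. By \eqref{eq:gap}, a further $s$ steps bring its $L^2$ distance from $1$ below $\exp(n^{1-c/8}-s/2n)=o(1)$.
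\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
Apply Lemma~\ref{lem:reduce} and then Lemma~\ref{lem:warm}, both with $B+1$ in place of $B$. The second lemma uses $o(N)$ steps, and the total heat time is less than $n^{-B}$. Further steps and further heat flow cannot increase the distance to $\mu$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Fix $s\in\R$ and let $t=\lfloor N+n/4+s\sqrt n/2\rfloor$.

\begin{lemma}\label{lem:clt}
The variable $2(\ell_t-N)/\sqrt n$ converges in law to $\mathcal N(s,1)$.
\end{lemma}

\begin{proof}
Let $m_u$ be the number of planes that would make step $u+1$ repeating. These planes are disjoint, so $m_u\le n/2$. A step removes from this set the planes that it intersects, and then adds its own plane. Each plane intersects $2n-3$ planes, including itself. Thus $|m_{u+1}-m_u|\le1$ and
\[
\E[m_{u+1}-m_u\mid\F_u]=1-(2n-3)m_u/N .
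\]
The martingale part of $m_t$ has variance at most $t$. So the compensator of the number $t-\ell_t$ of repeating steps is
\[
\sum_{u<t}\frac{m_u}N=\frac t{2n-3}+O_{\Prob}(1)=\frac n4+O_{\Prob}(1).
\]
The conditional variances $(m_u/N)(1-m_u/N)$ also sum to $n/4+O_{\Prob}(1)$. The increments are bounded, so the martingale central limit theorem \cite[Corollary~3.1]{HH} shows that $2(t-\ell_t-n/4)/\sqrt n$ converges to $\mathcal N(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each sequence of planes with $\ell_t<N$, the map from the angles to $X_t$ has rank less than $N$ everywhere, so its image is Haar-null. There are finitely many such sequences. By Lemma~\ref{lem:clt},
\[
d_n(t)\ge\Prob(\ell_t<N)=\Phi(-s)+o(1).
\]

For the upper bound, fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define the weight
\[
\psi=\chi\bigl(n^{-C_0-2}\Tr M_t^{-1}\bigr),
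\]
with $\psi=0$ when $M_t$ is singular. It is a smooth function of the angles. Proposition~\ref{prop:cov} and Lemma~\ref{lem:clt} give
\begin{equation}\label{eq:weight}
1-\E\psi\le\Prob(\ell_t<N+n^{1/4})+o(1)=\Phi(-s)+o(1).
\end{equation}
Let $\nu(A)=\E[\psi;X_t\in A]$. For smooth $F$ and $a\in\so(n)$, integration by parts in the angles gives
\[
\int\ip{\nabla F}a\,d\nu=-\E\bigl[F(X_t)\operatorname{div}_\theta(\psi J_t^\top M_t^{-1}a)\bigr].
\]
On the support of $\psi$, the matrices $M_t^{-1}$, $J_t$ and $\partial_{\theta_u}J_t$ are polynomially bounded. So the divergence is at most $n^{C_3}|a|$, with $C_3$ absolute. It follows that right translation by $e^a$ changes the $\nu$-measure of any set by at most $n^{C_3}|a|$. Since the Ricci curvature is nonnegative, the heat flow moves a point by mean distance at most $\sqrt{2N\tau}$ in time $\tau$. For $\tau=n^{-2C_3-4}$, we therefore have
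\[
\sup_A|\nu(A)-H_\tau\nu(A)|=o(1).
\]
Also $H_\tau\nu\le H_\tau\Law(X_t)$, and the right side is within $o(1)$ of $\mu$ by Proposition~\ref{prop:coarse}. Thus, uniformly over measurable sets $A$,
\[
\Prob(X_t\in A)\le1-\E\psi+\nu(A)\le1-\E\psi+\mu(A)+o(1).
\]
By \eqref{eq:weight}, $d_n(t)\le\Phi(-s)+o(1)$. The expansion of $\tau_{\rm mix}(\eps)$ follows because $d_n$ is nonincreasing and $N+n/4=n^2/2-n/4$.
\end{proof}

\end{document}
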